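\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ball}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathtt{Exp}}
\newcommand{\Log}{\mathtt{Log}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{The Optimal Cost of Riemannian Acceleration\\ via a Damped Proximal Extragradient Framework}
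\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, the first-order complexity of minimizing an $L$-smooth, $\mu$-strongly geodesically convex function on Hadamard manifolds with curvature in $[-K,0]$. Let $r$ bound the initial distance to the minimizer, $\kappa=L/\mu$ and $\zeta=\max\{1,r\sqrt K\}$. Reaching distance $\eps r$ costs the Euclidean $\sqrt\kappa\log(1/\eps)$ queries plus a burn-in. The burn-in is $\sqrt{\kappa\zeta}$ if $\zeta\le\kappa$, and $\kappa\log(2\min\{\zeta/\kappa,1/\eps\})$ otherwise. The proof has two parts: (i) a damped Riemannian accelerated hybrid proximal extragradient (A-HPE) method, which converges globally and needs to know neither $K$ nor $r$; and (ii) a lifting of Euclidean quadratics to hyperbolic space, which gives matching lower bounds even for randomized algorithms. This sharpens the eventual acceleration theorem of Jin and Sra to its optimal form, confirms the $\sqrt{\kappa\zeta}$ scaling conjectured by Criscitiello and Boumal, and shows that gradient descent is optimal when the curvature has no lower bound.
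\end{abstract}

\section{Introduction}\label{sec:intro}

Many problems that are nonconvex in their usual coordinates become convex along the geodesics of a suitable metric. Hadamard manifolds are the standard setting for such \emph{geodesically convex} (g-convex) problems \cite{Bacak}, and the complexity theory of first-order methods on them begins with Zhang and Sra \cite{ZS16}.

A central question in this theory is how much of Nesterov's acceleration survives curvature. Zhang and Sra \cite{ZS18} obtained acceleration near the minimizer. Ahn and Sra \cite{AS20} obtained it \emph{eventually}, that is, from any starting point after a burn-in period. Jin and Sra \cite{JS} placed both results in a Riemannian version of the A-HPE framework of Monteiro and Svaiter \cite{MS13}. Their main theorem has two cases. If the inexact proximal step is certified at a point of the geodesic joining the two main iterates, the burn-in is $\widetilde O(\kappa)$, where $\kappa=L/\mu$. Otherwise an additional distortion appears, and acceleration is proved only from within distance $O(K^{-1/2}\kappa^{-3/4})$ of the minimizer. They ask whether this locality is necessary.

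Later work measures the effect of curvature by $\zeta=\max\{1,r\sqrt K\}$, where $r$ bounds the initial distance. The method of Kim and Yang \cite{KY22} gains a constant factor every $O(\sqrt{\kappa\zeta})$ steps, as observed in \cite{CB23}, provided that its iterates stay in a prescribed ball. Mart\'inez-Rubio and Pokutta \cite{MP23} removed this proviso at the cost of $\widetilde O(\zeta^2\sqrt\kappa)$ gradients. Mart\'inez-Rubio, Roux, Criscitiello and Pokutta \cite{MRCP} need $\widetilde O(\sqrt{\zeta/(\lambda\mu)}+\zeta)$ constrained proximal subproblems with step $\lambda$. Zhou \cite{Zhou} recently gave an explicit accelerated method that preserves a prescribed region.

\paragraph{Motivation of this work.} The known lower bounds are smaller. Following \cite{HM21,CB22}, Criscitiello and Boumal \cite{CB23} proved that deterministic algorithms need $\widetilde\Omega(\zeta+\sqrt\kappa)$ queries in hyperbolic space, and conjectured that $\sqrt{\kappa\zeta}$ is the truth. Their companion conjecture for Lipschitz functions was recently proved for deterministic algorithms by Wu et al.\ \cite{Wu} and by Criscitiello \cite{C26}, who leaves the smooth case to future work. Moreover, hyperbolic space only admits the regime $\zeta=O(\kappa)$, so it cannot show what happens at larger curvature. To our knowledge, the optimal length of the burn-in has therefore remained unknown.

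\paragraph{Overview and main contributions.} We find this length in both regimes, with no logarithmic gaps.
\begin{list}{--}{\leftmargin=1em}
\item Section~\ref{sec:main} states matching upper and lower bounds on the query complexity.
\item Section~\ref{sec:upper} introduces damped Riemannian A-HPE. It converges from every starting point, with or without additional distortion, and its iterates provably stay bounded. With a curvature-free warm-up and restarts, it attains the upper bound without knowing $K$ or $r$.
\item Section~\ref{sec:lower} proves the lower bounds for randomized algorithms. We first obtain $\Omega(\sqrt{\kappa\zeta})$, and then chain hard instances across scales to cover $\zeta>\kappa$.
\item Section~\ref{sec:special} derives gradient and extragradient methods as special cases, and settles the smooth case without strong convexity.
\end{list}

\paragraph{Notation and terminology.} Throughout, $\M$ is a finite-dimensional Hadamard manifold with sectional curvature in $[-K,0]$; the value $K=\infty$ means that no lower bound is assumed. We write $\Log_x=\Exp_x^{-1}$, $\Gamma_x^y$ for parallel transport along the geodesic, $\Ball(x,r)$ for the closed ball, and $d_w(x,y)=\|\Log_wx-\Log_wy\|$. A function $f$ is $\mu$-strongly g-convex if $f(y)\ge f(x)+\ip{g}{\Log_xy}+\frac\mu2d^2(x,y)$ for all $x,y$ and $g\in\partial f(x)$. It is $L$-smooth on a ball if $\|\Gamma_x^y\nabla f(x)-\nabla f(y)\|\le Ld(x,y)$ there. We fix a minimizer $x^*$ and put $f^*=f(x^*)$ and $D(x)=\frac12d^2(x,x^*)$. We use the standard comparison facts \cite{Petersen}
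\begin{equation}\label{eq:comp}
d_w(x,y)\le d(x,y),\qquad \nabla D(x)=-\Log_xx^*,\qquad I\preceq\Hess D(x)\preceq\bigl(1+\sqrt K\,d(x,x^*)\bigr)I.
\end{equation}

\section{The Complexity of Riemannian Acceleration}\label{sec:main}

An \emph{instance} consists of a manifold $\M$, a point $x_0$, and a differentiable, $\mu$-strongly g-convex, $L$-smooth function $f$ with $d(x_0,x^*)\le r$. A query at any $x\in\M$ returns $f(x)$ and $\nabla f(x)$ exactly. An algorithm knows $\M$ and $x_0$, may be randomized, and may output a point that it has not queried. Define
\begin{equation}\label{eq:T}
\mathcal T=\mathcal B+\sqrt\kappa\log\frac1\eps,\qquad
\mathcal B=\begin{cases}\sqrt{\kappa\zeta},&\zeta\le\kappa,\\[2pt] \kappa\log\bigl(2\min\{\zeta/\kappa,\,1/\eps\}\bigr),&\zeta>\kappa.\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that the following hold for all $\kappa\ge9$, $0<\eps\le2^{-10}$, $r>0$ and $K\in[0,\infty]$.
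\begin{enumerate}[(1)]
\item One deterministic method, whose only parameters are $\mu$ and $L$, finds $\hat x$ with $f(\hat x)-f^*\le\frac\mu2\eps^2r^2$, and hence $d(\hat x,x^*)\le\eps r$, within $C\mathcal T$ queries. It suffices that $f$ be $L$-smooth on $\Ball(x^*,10r)$.
\item There is a manifold with curvature in $[-K,0]$ on which every randomized algorithm making at most $c\mathcal T$ queries fails in the following sense. For some instance, in which $f$ is $C^\infty$ and globally $L$-smooth, its output satisfies $d(\hat x,x^*)>\eps r$ with probability at least $9/10$.
\item If $0<K<\infty$ and $\kappa\ge C\zeta$, then (2) also holds on a hyperbolic space of curvature $-K$, with $f$ being $L$-smooth on $\Ball(x^*,10r)$.
\end{enumerate}
\end{theorem}

Part (2) concerns exactly the function class of \cite{JS}. The two restrictions in (3) cannot be avoided: in hyperbolic space, strong convexity and smoothness on a ball of radius $r$ force $\kappa=\Omega(\zeta)$ \cite{CB22,CB23}.

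The theorem shows that the curvature cost is paid once, and does not multiply $\log(1/\eps)$. For $\zeta\le\kappa$, the burn-in $\widetilde O(\kappa)$ of \cite{JS} drops to $\Theta(\sqrt{\kappa\zeta})$. For $\zeta>\kappa$, a burn-in of order $\kappa$ times a logarithm is necessary. Once $\zeta\ge\kappa/\eps$, and in particular for $K=\infty$, the complexity is $\Theta(\kappa\log(1/\eps))$, and gradient descent with a suitable step schedule attains it.

\subsection{Overview of the proof of Theorem~\ref{thm:main}}

Both bounds reflect the cost $\min\{\kappa,\sqrt{\kappa\zeta}\}$ of halving the distance to $x^*$. Each halving also halves $\zeta$, until $\zeta=1$, and summing these costs gives \eqref{eq:T}.

For the upper bound, we charge every curvature error to the kinetic energy of the iterates. By \eqref{eq:comp}, each such error is at most $O(\zeta)$ times a squared step length, whichever tangent space it arises in. Friction proportional to $\zeta$ dissipates enough energy to pay for all of them.

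For the lower bound, we place $x^*$ at height $e^{-R}$ above a point $\xi\in\R^n$ in the upper half-space model. Approaching $x^*$ requires knowing $\xi$ to accuracy $e^{-\Omega(R)}$. We build a g-convex function with condition number $O(R/\delta)$ that reveals $\xi$ only through a Euclidean quadratic with condition number $1/\delta$. Minimizing the quadratic to this accuracy takes $\Omega(R/\sqrt\delta)=\Omega(\sqrt{\kappa R})$ queries. Full proofs are in the appendices.

\section{Damped Riemannian A-HPE}\label{sec:upper}

\subsection{The proposed framework}

\begin{definition}\label{def:step}
Fix $\lambda>0$, $\sigma\in[0,1)$ and $\rho\ge0$. A triple $(x,w,g)$ with $g\in T_w\M$ is a \emph{proximal step at $y$} if, with $\ell=d_w(x,y)$, we have $d(w,y)\le\rho\ell$ and
\begin{equation}\label{eq:step}
f(u)\ge f(x)+\frac\lambda2\|g\|^2+\frac{1-\sigma^2}{2\lambda}\ell^2+\ip{g}{\Log_wu-\Log_wy}\qquad\text{for all }u\in\M.
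\end{equation}
\end{definition}

The inexact proximal operator of \cite{JS} satisfies \eqref{eq:step}; see Proposition~\ref{prop:cases}. The condition $d(w,y)\le\rho\ell$ plays the role of the regularity conditions on $w$ in that paper. In Algorithm~\ref{alg}, the vector $p_k\in T_{x_k}\M$ points from $x_k$ to the extragradient iterate of A-HPE. The parameter $M$ sets the friction. Friction that grows with curvature was used earlier in \cite{Alimisis,KY22}.

\begin{algorithm}[h]
\caption{Damped Riemannian A-HPE}\label{alg}
\KwIn{initial point $x_0$, parameters $\lambda,\sigma,\rho$, damping $M$}
$p_0\gets0$ and $t_0\gets1+2/(1-\sigma^2)$\\
\For{$k=0,1,\dots$}{
$v_k\gets p_k/t_k$ and $y_k\gets\Exp_{x_k}(v_k)$\\
choose a proximal step $(x_{k+1},w_k,g_k)$ at $y_k$\\
$z_k\gets(1-t_k)\Log_{w_k}x_k+t_k(\Log_{w_k}y_k-\lambda g_k)$\\
$p_{k+1}\gets\Gamma_{w_k}^{x_{k+1}}(z_k-\Log_{w_k}x_{k+1})$ and $t_{k+1}\gets t_k+1/(3M)$
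}
\end{algorithm}

Write $\Delta_k=f(x_k)-f^*$. The next theorem needs neither smoothness nor strong convexity.

\begin{theorem}\label{thm:ahpe}
Let $f$ be g-convex, and let $M$ and $R$ satisfy
\[
R^2\ge D(x_0)+Mt_0^2\lambda\Delta_0,\qquad M\ge28(1+\rho)^2(1+3R\sqrt K).
\]
Suppose that proximal steps are available at all points of $\Ball(x^*,3R)$. Then all $x_k,y_k,w_k$ lie in this ball, and $\Delta_k\le18MR^2/(\lambda k^2)$ for all $k\ge1$.
\end{theorem}

If $K<\infty$, suitable $M$ and $R$ exist for every $x_0$, since the first condition only asks $R$ to grow like $\sqrt M$.

\subsection{Potential function analysis}

As in the analysis of damped inertial dynamics \cite{Alvarez}, we track an energy and a distance term separately:
\[
E_k=\lambda\Delta_k+\Bigl(\frac12+\frac1{4t_k}\Bigr)\|v_k\|^2,\qquad W_k=D(x_k)+\ip{\nabla D(x_k)}{p_k}.
\]
The size of step $k$ is measured by $s_k^2=\|v_k\|^2+\|v_{k+1}\|^2+d_{w_k}^2(x_{k+1},y_k)$.

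\begin{lemma}\label{lem:energy}
On any Hadamard manifold, $E_{k+1}\le E_k-s_k^2/(4t_k)$.
\end{lemma}

\begin{lemma}\label{lem:dist}
Let $M\ge1$. If $x_k,y_k,w_k,x_{k+1}$ lie in a ball on which $\Hess D\preceq HI$, then
\[
W_{k+1}\le W_k-t_k\lambda\Delta_{k+1}+6(1+\rho)^2Ht_ks_k^2.
\]
\end{lemma}

Together these lemmas show that $Mt_k^2E_k+W_k$ is nonincreasing, which yields Theorem~\ref{thm:ahpe}.

\subsection{A curvature-free warm-up}

Theorem~\ref{thm:ahpe} is sharpest when $\Delta_0$ is already small. We must therefore reduce the gap first, without drifting away from $x^*$. For constant-step gradient descent, the bounds of \cite{MRP24} on this drift depend on the curvature, and curvature-free rates are known for other schemes \cite{MP23,Shu}. Slowly increasing the step size gives both properties with explicit steps.

\begin{proposition}\label{prop:warm}
Let $\M$ be any Hadamard manifold and $d_0=d(x_0,x^*)$. Let $f$ be g-convex, and $L$-smooth on $\Ball(x^*,2d_0)$. For $0\le k<N$, set $x_{k+1}=\Exp_{x_k}(-\eta_k\nabla f(x_k))$ with $\eta_k=(2k+3)/(36NL)$. Then $D(x_N)\le d_0^2$ and $f(x_N)-f^*\le36Ld_0^2/N$.
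\end{proposition}

\subsection{Global acceleration}

Fix a realization of the proximal step that uses $O(1)$ queries, with $\lambda=\Theta(1/L)$ and constant $\sigma,\rho$. Given a guess $Z\in[1,\infty]$ for $\zeta$, a \emph{stage} does the following.
\begin{itemize}
\item If $Z\ge\kappa$, it runs the warm-up with $N=\lceil288\kappa\rceil$.
\item Otherwise it sets $M=168(1+\rho)^2Z$ and runs the warm-up with $N=\lceil36Mt_0^2\lambda L\rceil$. It then runs $\lceil17\sqrt{M/(\lambda\mu)}\,\rceil$ iterations of Algorithm~\ref{alg}.
\end{itemize}

\begin{corollary}\label{cor:stage}
A stage uses $O(\sqrt{\kappa\min\{\kappa,Z\}})$ queries. If it starts at distance $d$ from $x^*$ and $Z\ge\min\{\kappa,d\sqrt K\}$, then its output $x$ satisfies $f(x)-f^*\le\mu d^2/8$, and so $d(x,x^*)\le d/2$.
\end{corollary}

To avoid knowing $K$ and $r$, we let the budget choose the guess. Put $b(i)=\sum_{l=1}^i\sqrt{\kappa\min\{\kappa,2^l\}}$. In rounds $Q=1,2,4,\dots$, the method of Theorem~\ref{thm:main}(1) makes two runs from $x_0$:
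\begin{enumerate}[(a)]
\item $\lfloor Q/\kappa\rfloor$ consecutive stages with $Z=\infty$;
\item stages with $Z=2^i,2^{i-1},\dots,2$, where $i\ge0$ is maximal with $b(i)\le Q$, followed by $\lfloor Q/\sqrt\kappa\rfloor$ stages with $Z=1$.
\end{enumerate}
Among the endpoints of all completed runs, it keeps the one with the smallest function value.

\section{From Euclidean to Riemannian Lower Bounds}\label{sec:lower}

In this section $o(1)$ refers to the limit of large dimension $n$, uniformly over algorithms, with all other parameters fixed.

\subsection{The Euclidean building block}

Let $0<\delta\le1/9$ and $\alpha=(1-\sqrt\delta)/(1+\sqrt\delta)$, and let $S$ be a Haar-distributed orthogonal $n\times n$ matrix. Define
\[
\phi(u)=\frac{\|(I-\alpha S)u-\sqrt{1-\alpha^2}\,e_1\|^2}{(1+\alpha)^2}=\|u-\xi\|_A^2,\qquad \xi=\sqrt{1-\alpha^2}\,(I-\alpha S)^{-1}e_1.
\]
Here $\|u\|_A^2=\ip{u}{Au}$, and $A=(I-\alpha S)^\top(I-\alpha S)/(1+\alpha)^2$ satisfies $\delta I\preceq A\preceq I$.

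\begin{lemma}\label{lem:quad}
If a randomized algorithm makes $T$ queries to $(\phi,\nabla\phi)$ and outputs $\hat u$, then with probability $1-o(1)$ we have $\|\xi\|\le2$ and $\|\hat u-\xi\|\ge\frac14e^{-6T\sqrt\delta}$.
\end{lemma}

This is a form of the classical bound of Nemirovski and Yudin \cite{NY83}. Randomized versions are proved by Derezi\'nski, Epperly and Meyer \cite{DEM} and by Shamir \cite{Shamir}, whose argument also uses random orthogonal matrices. We include a proof of the precise form that we need.

\subsection{The basic case: one curvature scale}

Realize $\HH^{n+1}$ as $\{(u,h):u\in\R^n,\ h>0\}$ with metric $(\|du\|^2+dh^2)/h^2$, and put $o=(0,1)$. We write a tangent vector at $(u,h)$ as $X=h(U,\tau)$, so that $\|X\|^2=\|U\|^2+\tau^2$. The next lemma is the key to the construction.

\begin{lemma}[Lifting a quadratic]\label{lem:lift}
Let $0\prec A\preceq I$, $\xi\in\R^n$ and $\omega(u,h)=\log(1+\|u-\xi\|_A^2/h^2)$. Then
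\[
\|U\|_A^2\le\Hess\omega(X,X)\le4\|X\|^2,\qquad\|\nabla\omega\|\le2.
\]
\end{lemma}

For $A=I$, the function $\omega$ is twice the $\log\cosh$ of the distance to a vertical geodesic. Criscitiello \cite{C26} uses a correction of that kind to extend g-convex functions from subspaces. Here the anisotropy of $A$ is what hides $\xi$. Our hard function is essentially
\begin{equation}\label{eq:P}
P(u,h)=\tfrac12(\log h+R)^2+\frac{6R}{\delta}\log\Bigl(1+\frac{s^2\phi(u/s)}{h^2}\Bigr),
\end{equation}
where $s\in(0,1]$ is a scale. The first term pulls toward height $e^{-R}$ and carries no information. It can be concave in the horizontal directions, but the second term makes up for this. Far from $o$ we glue $P$ to a radial function, much as in \cite{CB22}.

To obtain global smoothness we also flatten the space. Let $\N$ be $\R^{n+1}$ with the polar metric $d\varrho^2+\nu(\varrho)^2\mathfrak g_{\mathbb S^n}$, where
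\[
\nu''=\gamma\nu,\qquad\nu(0)=0,\qquad\nu'(0)=1,
\]
and $\gamma:[0,\infty)\to[0,1]$ is smooth, equal to $1$ on $[0,4R]$ and to $0$ on $[5R,\infty)$. We identify the ball of radius $4R$ about its pole with $\Ball(o,4R)\subset\HH^{n+1}$.

\begin{proposition}\label{prop:block}
There is a universal $C_1\ge1$ such that the following holds for $R\ge16$, $0<\delta\le1/9$ and $0<s\le1$. The manifold $\N$ is Hadamard, with curvature in $[-1,0]$. On each of $\N$ and $\HH^{n+1}$ there are a fixed smooth function $G$ and a random smooth function $F$ such that:
\begin{enumerate}[(a)]
\item $F$ has minimum $0$ at $x^*=(s\xi,e^{-R})$, where $\|\xi\|\le2$, and $d(o,x^*)\le R+2$.
\item The Hessian eigenvalues of $F$ and $G$ at $x$ are at least $1$. They are at most $C_1R/\delta$ on $\N$, and at most $C_1R/\delta+d(o,x)$ on $\HH^{n+1}$.
\item $0\le F-G\le C_1R^2/\delta$, with $F=G$ outside $\Ball(o,3R)$. Also $\|\nabla F\|,\|\nabla G\|\le C_1R/\delta$ on $\Ball(o,4R)$.
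\item The output of any randomized algorithm making $T$ queries to $F$ satisfies, with probability $1-o(1)$,
\[
d(\hat x,x^*)\ge\min\bigl\{2R,\ \arsinh\bigl(\tfrac s4e^{R-6T\sqrt\delta}\bigr)\bigr\}.
\]
In particular, $d(\hat x,x^*)\ge R/2$ if $s=1$ and $T\le R/(24\sqrt\delta)$.
\end{enumerate}
\end{proposition}

\subsection{The general case: chaining curvature scales}

When $\zeta>\kappa$, we make the algorithm solve several such problems, on smaller and smaller copies of $\N$. A plain sum would let it solve them in parallel, so we lock each problem until the previous one is solved.

Take $\delta=1/9$, $s=1$ and independent copies $F_0,\dots,F_J$ of $F$. Let $\M=\N^{J+1}$, where the metric of factor $j$ is multiplied by $\theta^{2j}$, and start at $(o,\dots,o)$. Fix a smooth nonincreasing $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac1{16}]$ and $0$ on $[\frac18,\infty)$. For $x=(x_0,\dots,x_J)$ define
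\begin{equation}\label{eq:chain}
f(x)=F_0(x_0)+\sum_{j=1}^J\theta^{2j}\bigl[G(x_j)+\chi_{j-1}(x_{j-1})H_j(x_j)\bigr],\qquad
\chi_j=\chi(F_j/R^2),\quad H_j=F_j-G-9C_1R^2.
\end{equation}

\begin{proposition}\label{prop:chain}
There are universal $\theta\in(0,1/2]$ and $C_2\ge2$ such that the following holds for all $R\ge16$ and $J\ge0$. The curvature of $\M$ lies in $[-\theta^{-2J},0]$. The function $f$ is globally strongly g-convex and smooth, with condition number at most $C_2R$, and its minimizer is within $2R$ of the starting point. Any randomized algorithm making fewer than $(J+1)\lfloor R/8\rfloor$ queries has $d(\hat x,x^*)\ge\theta^JR/2$ with probability $1-o(1)$.
\end{proposition}

\section{Special Cases of Damped A-HPE}\label{sec:special}

\begin{proposition}\label{prop:cases}
Let $f$ be g-convex. In (i) and (ii), let $x=\Exp_y(-\lambda\nabla f(y))$ and let $f$ be $L$-smooth on $\Ball(x^*,2d(y,x^*))$.
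\begin{enumerate}[(i)]
\item \emph{Gradient step.} If $\lambda L\le\sigma^2$, then $(x,y,\nabla f(y))$ is a proximal step at $y$ with $\rho=0$.
\item \emph{Extragradient step.} If $\lambda L\le\sigma$, then $(x,x,\nabla f(x))$ is a proximal step at $y$ with $\rho=1$.
\item \emph{The inexact proximal operator of \cite{JS}.} Let $f$ be $\mu$-strongly g-convex. Given $x,y,w$ and $v\in T_w\M$, put $X=\Log_wx$ and $Y=\Log_wy$. Suppose that $v-\mu X\in\partial f(w)$ and
\[
\frac{\|X-Y+\lambda v\|^2}{2(1+\lambda\mu)^2}+\frac{\lambda\bigl(f(x)-f(w)-\ip Xv+\frac\mu2\|X\|^2\bigr)}{1+\lambda\mu}\le\frac{\sigma^2\|X-Y\|^2}{2(1+\lambda\mu)^2}.
\]
Then \eqref{eq:step} holds with $g=(v-\mu X+\mu Y)/(1+\lambda\mu)$. Moreover, $d(w,y)\le2d_w(x,y)$ whenever $w=y$ or $d(x,w)\le\frac13d(x,y)$.
\end{enumerate}
\end{proposition}

Step (i) gives a Nesterov-type method. Step (ii) gives a damped form of the accelerated extragradient method RAXGD, for which \cite{JS} proves only local acceleration. With either step, the method of Section~\ref{sec:upper} is globally optimal.

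Our bounds also cover the conjecture of \cite{CB23} for smooth functions that are not strongly convex.

\begin{corollary}\label{cor:convex}
For $L$-smooth g-convex $f$ and $\eps\le2^{-25}$, the deterministic and randomized complexities of reaching $f(\hat x)-f^*\le\eps Lr^2$ are both $\Theta(\min\{1/\eps,\sqrt{\zeta/\eps}\})$. If $\zeta\ge32$ and $\eps\zeta$ is below a universal constant, the lower bound holds on hyperbolic space with globally $L$-smooth $f$.
\end{corollary}

\section{Conclusion and Future Directions}

We have determined the cost of Riemannian acceleration for every curvature bound, and shown that a damped form of A-HPE attains it. In particular, once enough friction is added, the additional distortion identified in \cite{JS} does not obstruct global convergence. Several questions remain.

First, our upper bound concerns a damped and restarted method. We do not decide whether the original iteration of \cite{JS} converges globally, and we do not recover its exact limiting rate constant. We also do not know whether the condition $d(w,y)\le\rho\ell$ can be dropped from Theorem~\ref{thm:ahpe}.

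Second, our lower bounds use a large dimension, which we have not optimized. The complexity in fixed dimension, and on specific spaces such as the positive definite matrices, is not settled here.

Finally, a single Hessian query reveals a quadratic. Our construction therefore does not apply to higher-order methods, for which we refer to Han \cite{Han}.

\appendix

\section{Details and Proofs of Section~\ref{sec:upper}}

\subsection{Potential function analysis}

Fix $k$ and drop it from $t_k,w_k,g_k,z_k,s_k$. In $T_w\M$ put
\[
X=\Log_wx_k,\quad Y=\Log_wy_k,\quad X^+=\Log_wx_{k+1},\quad m=Y-X,\quad e=X^+-Y+\lambda g,
\]
and let $\ell=\|X^+-Y\|$. Taking $u=x_{k+1}$ in \eqref{eq:step} and multiplying by $2\lambda$ gives $\|e\|\le\sigma\ell$. Hence $\lambda\|g\|\le2\ell$. With $\bar s=(1+\rho)s$, the condition $\|Y\|\le\rho\ell$ and \eqref{eq:comp} give
\begin{equation}\label{eq:lengths}
\|m\|\le\|v_k\|\le s,\qquad\|X\|,\ \|Y\|,\ \|X^+\|\le\bar s.
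\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Take $u=x_k$ in \eqref{eq:step}, multiply by $\lambda$ and complete the square:
\[
\lambda\Delta_{k+1}+\tfrac12\|m-\lambda g\|^2+\tfrac{1-\sigma^2}2\ell^2\le\lambda\Delta_k+\tfrac12\|m\|^2\le\lambda\Delta_k+\tfrac12\|v_k\|^2.
\]
We have $z-X^+=(t-1)(m-\lambda g)-e$ and $\|v_{k+1}\|\le\|z-X^+\|/t$. Convexity of the squared norm gives $\|v_{k+1}\|^2\le(1-\frac1t)\|m-\lambda g\|^2+\frac1t\ell^2$. Since $t-1\ge2/(1-\sigma^2)$, it follows that
\[
\|m-\lambda g\|^2\ge(1+\tfrac1t)\|v_{k+1}\|^2-\tfrac{1-\sigma^2}2\ell^2.
\]
Therefore
\[
\lambda\Delta_{k+1}+\bigl(\tfrac12+\tfrac1{2t}\bigr)\|v_{k+1}\|^2+\tfrac{1-\sigma^2}4\ell^2\le\lambda\Delta_k+\tfrac12\|v_k\|^2=E_k-\tfrac1{4t}\|v_k\|^2.
\]
The lemma follows from $t_{k+1}\ge t$ and $1-\sigma^2\ge1/t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dist}]
Balls are convex, so for $a,b$ in the given ball,
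\[
0\le D(b)-D(a)-\ip{\nabla D(a)}{\Log_ab}\le\tfrac H2d^2(a,b),\qquad\|\Gamma_a^b\nabla D(a)-\nabla D(b)\|\le Hd(a,b).
\]
Note that $H\ge1$. Since $\|p_{k+1}\|=t_{k+1}\|v_{k+1}\|\le2ts$, these bounds and \eqref{eq:lengths} give
\begin{align*}
W_{k+1}&\le D(w)+\ip{\nabla D(w)}{X^+}+\tfrac H2\bar s^2+\ip{\nabla D(w)}{z-X^+}+2Ht\bar s^2\\
&\le D(w)+\ip{\nabla D(w)}{z}+3Ht\bar s^2.
\end{align*}
Recall that $z=(1-t)X+tY-t\lambda g$, where $1-t<0$. For the first two terms,
\begin{align*}
D(w)+\ip{\nabla D(w)}{(1-t)X+tY}&\le(1-t)D(x_k)+tD(y_k)+\tfrac12Ht\bar s^2\\
&\le D(x_k)+t\ip{\nabla D(x_k)}{v_k}+Ht\bar s^2=W_k+Ht\bar s^2.
\end{align*}
For the last term, use \eqref{eq:step} with $u=x^*$ and $\nabla D(w)=-\Log_wx^*$:
\[
-t\lambda\ip{\nabla D(w)}{g}\le-t\lambda\Delta_{k+1}+t\lambda\ip gY\le-t\lambda\Delta_{k+1}+2t\bar s^2.
\]
Adding the three estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ahpe}]
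Let $\Phi_k=Mt_k^2E_k+W_k$ and $H=1+3R\sqrt K$. We prove $\Phi_k\le R^2$ by induction; the case $k=0$ is a hypothesis. Since
\[
W_k\ge\tfrac14d^2(x_k,x^*)-t_k^2\|v_k\|^2,\qquad\|v_k\|^2\le2E_k,
\]
the bound $\Phi_k\le R^2$ gives $\frac14d^2(x_k,x^*)+(M-2)t_k^2E_k\le R^2$. Hence
\begin{equation}\label{eq:bounded}
d(x_k,x^*)\le2R,\qquad E_k\le2R^2/(Mt_k^2).
\end{equation}
In particular $\|v_k\|\le R$, so $y_k\in\Ball(x^*,3R)$ and the proximal step is available. Lemma~\ref{lem:energy} gives $s_k^2\le4t_kE_k$. As $t_k\ge3$ and $M\ge28(1+\rho)^2$, we get $\bar s^2\le R^2/10$. By \eqref{eq:lengths}, $w_k$ and $x_{k+1}$ are within $2\bar s\le R$ of $x_k$. So Lemma~\ref{lem:dist} applies on $\Ball(x^*,3R)$.

Now $M(t_{k+1}^2-t_k^2)=\frac23t_k+\frac1{9M}\le t_k$ and $E_{k+1}\le\lambda\Delta_{k+1}+s_k^2$. The two lemmas yield
\begin{align*}
\Phi_{k+1}-\Phi_k&\le t_kE_{k+1}-\tfrac M4t_ks_k^2-t_k\lambda\Delta_{k+1}+6(1+\rho)^2Ht_ks_k^2\\
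&\le t_ks_k^2\bigl(1-\tfrac M4+6(1+\rho)^2H\bigr)\le0.
\end{align*}
This completes the induction. The rate follows from \eqref{eq:bounded}, $\lambda\Delta_k\le E_k$ and $t_k\ge k/(3M)$.
\end{proof}

\subsection{The warm-up}

\begin{proof}[Proof of Proposition~\ref{prop:warm}]
Put $a_k=(k+1)^2/(36NL)$ and $d_k=d(x_k,x^*)$. Then
\[
\eta_k=a_{k+1}-a_k,\qquad L\eta_k\le\tfrac1{12},\qquad L\eta_k^2/a_k\le\tfrac1{4N}.
\]
Let $\Psi_k=a_k\Delta_k+\frac12d_k^2$, so that $\Psi_0\le\frac{37}{72}d_0^2$. We show that $\Psi_k\le d_0^2$ implies $(1-\frac1{4N})\Psi_{k+1}\le\Psi_k$. By induction and Bernoulli's inequality this gives $\Psi_k\le\frac43\Psi_0\le d_0^2$ for all $k\le N$, which proves both claims.

Write $\eta=\eta_k$ and $g=\nabla f(x_k)$. The step has length $\eta\|g\|\le d_k/12$ and $d_k\le\sqrt2d_0$, so it stays in $\Ball(x^*,2d_0)$. The function $\Theta=f+\frac1{2\eta}d^2(\cdot,x_k)$ is $(1/\eta)$-strongly g-convex. Let $\bar x$ be its minimizer. Convexity and smoothness of $f$ give
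\[
\Theta(\bar x)\ge f(x_k)-\tfrac\eta2\|g\|^2\ge f(x_{k+1}),\qquad\Theta(x_{k+1})\le f(x_k)-\tfrac\eta2\|g\|^2+\tfrac{L\eta^2}2\|g\|^2.
\]
Apply $\Theta(u)\ge\Theta(\bar x)+\frac1{2\eta}d^2(u,\bar x)$ with $u=x_{k+1}$ and with $u=x^*$:
\[
d^2(x_{k+1},\bar x)\le L\eta^3\|g\|^2,\qquad\tfrac12d^2(\bar x,x^*)\le\tfrac12d_k^2-\eta\Delta_{k+1}.
\]
The triangle inequality gives $\frac12d_{k+1}^2\le\frac12d^2(\bar x,x^*)+d_{k+1}d(x_{k+1},\bar x)$. Hence
\begin{align*}
\Psi_{k+1}-\Psi_k&\le a_k(\Delta_{k+1}-\Delta_k)+d_{k+1}\sqrt{L\eta^3}\,\|g\|\\
&\le-\tfrac{a_k\eta}2\|g\|^2+d_{k+1}\sqrt{L\eta^3}\,\|g\|\le\frac{L\eta^2}{2a_k}d_{k+1}^2\le\frac{\Psi_{k+1}}{4N}.\qedhere
\end{align*}
\end{proof}

\subsection{Global acceleration}

\begin{proof}[Proof of Corollary~\ref{cor:stage}]
The query count is immediate, since $Z\le\sqrt{\kappa Z}$ when $Z<\kappa$. If $Z\ge\kappa$, Proposition~\ref{prop:warm} gives a gap of at most $36Ld^2/(288\kappa)=\mu d^2/8$.

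Otherwise $Z\ge\max\{1,d\sqrt K\}$. The warm-up ends at a point $x'$ with $D(x')\le d^2$ and $Mt_0^2\lambda(f(x')-f^*)\le d^2$. Take $R=\sqrt2d$, so that $1+3R\sqrt K\le6Z$. Theorem~\ref{thm:ahpe} applies. After $k\ge17\sqrt{M/(\lambda\mu)}$ iterations the gap is at most $36Md^2/(\lambda k^2)\le\mu d^2/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Use the gradient step of Proposition~\ref{prop:cases}(i), with $\sigma=1/2$ and $\lambda=1/(4L)$. A stage as in Corollary~\ref{cor:stage} then needs smoothness only on $\Ball(x^*,6\sqrt2d)$, which lies in $\Ball(x^*,10r)$ when $d\le r$. Round $Q$ costs $O(Q)$ queries whether or not its guesses are correct.

Let $m=\lceil\log_2(1/\eps)\rceil$. A run of at least $m$ stages, all satisfying the condition of Corollary~\ref{cor:stage}, ends with a gap of at most $\frac\mu24^{-m}r^2\le\frac\mu2\eps^2r^2$. It suffices to find such a run in a round with $Q=O(\mathcal T)$.

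If $\zeta\ge\kappa/\eps$, then $m\kappa=O(\mathcal T)$, and run (a) works once $Q\ge m\kappa$.

Otherwise let $i^*=\lceil\log_2\zeta\rceil$. The terms of $b(i^*)$ with $2^l\le\kappa$ form a geometric series with sum $O(\sqrt{\kappa\min\{\kappa,\zeta\}})$. The remaining terms equal $\kappa$, and there are at most $2+\log_2(\zeta/\kappa)$ of them if there are any. Hence $b(i^*)=O(\mathcal B)$. Once $Q\ge\max\{b(i^*),m\sqrt\kappa\}$, run (b) has at least $m$ stages and its first guess is at least $\zeta$. Each stage at least halves the distance and at most halves the guess, so all its guesses are valid.
\end{proof}

\section{Details and Proofs of Section~\ref{sec:lower}}

\subsection{The Euclidean building block}

\begin{lemma}\label{lem:haar}
Suppose that a randomized algorithm makes $t$ adaptive products with $S$ or $S^\top$ and outputs a unit vector $\hat u$. For each fixed $j>t$, we have $\ip{\hat u}{S^je_1}\to0$ in probability, uniformly over algorithms.
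\end{lemma}

\begin{proof}
After the output, let the algorithm make $j$ more products with $S$, to compute $Se_1,\dots,S^je_1$. Put $m=t+j$. We may assume that product $i$ reveals a pair $(v_i,w_i)$ with $w_i=Sv_i$, and that the $v_i$ are orthonormal. Indeed, a query to $S$ can be replaced by its normalized component orthogonal to the earlier $v$'s, or by any unit vector orthogonal to them if that component vanishes. Queries to $S^\top$ are treated likewise, using the $w$'s. Call $i$ \emph{forward} if the algorithm chooses $v_i$, and \emph{backward} if it chooses $w_i$.

By invariance of Haar measure, a forward answer $w_i$ is, given the past, uniform on the unit sphere orthogonal to $w_1,\dots,w_{i-1}$. The same holds for backward answers, with $v$ in place of $w$. So the inner product of an answer with a unit vector determined by the past has second moment at most $1/(n-m)$. With probability $1-o(1)$, all of the following are therefore at most $n^{-1/4}$ in absolute value:
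\begin{itemize}
\item $\ip{v_l}{w_i}$ for $i$ forward and $l\le i$;
\item $\ip{v_i}{w_l}$ for $i$ backward and $l\le i$;
\item $\ip{\hat u}{w_i}$ for $i>t$.
\end{itemize}
Since $e_1,\dots,S^{j-1}e_1$ lie in the span of the $v_i$,
\[
\ip{\hat u}{S^je_1}=\sum_{i_1,\dots,i_j}\ip{\hat u}{w_{i_j}}\ip{v_{i_j}}{w_{i_{j-1}}}\cdots\ip{v_{i_2}}{w_{i_1}}\ip{v_{i_1}}{e_1}.
\]
We claim that every term has a factor from the list. If the largest index $i$ in the term exceeds $t$, then $i$ is forward, and any factor containing $w_i$ is on the list. Otherwise, since $j>t$, we have $i_a=i_b$ for some $a<b$. Let $i$ be the largest of $i_a,\dots,i_b$. The term contains factors $\ip{v_l}{w_i}$ and $\ip{v_i}{w_{l'}}$ with $l,l'\le i$, and one of the two is on the list. The sum is thus at most $m^jn^{-1/4}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quad}]
A query to $(\phi,\nabla\phi)$ can be answered with one product with $S$ and one with $S^\top$, so put $t=2T$. The series $\xi=\sqrt{1-\alpha^2}\sum_{j\ge0}\alpha^jS^je_1$ converges uniformly in $S$ and $n$. Lemma~\ref{lem:haar}, with no products and output $e_1$, shows that the vectors $S^je_1$ are asymptotically orthonormal. For $\xi'=S^{t+1}\xi$ we therefore have, in probability,
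\[
\|\xi'\|=\|\xi\|\to1,\qquad\ip{\xi}{\xi'}\to\alpha^{t+1}.
\]
The same lemma gives $\ip{\hat u}{\xi'}/\max\{1,\|\hat u\|\}\to0$. If $\|\hat u\|>3$ and $\|\xi\|\le2$, then $\|\hat u-\xi\|\ge1$. If $\|\hat u\|\le3$, then
\[
\|\hat u-\xi\|\ge\ip{\xi-\hat u}{\xi'}/\|\xi'\|\ge\tfrac12\alpha^{2T+1}
\]
outside an event of probability $o(1)$. Finally, $\alpha\ge1/2$ and $\log(1/\alpha)\le2\sqrt\delta/(1-\delta)\le3\sqrt\delta$.
\end{proof}

\subsection{The basic case}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $\partial^2$ denote the Euclidean second derivative. For the conformal metric of the half-space, every smooth function $\varphi$ satisfies
\[
\Hess\varphi(X,X)=\partial^2\varphi(X,X)+2\tau\,d\varphi(X)-\|X\|^2h\,\partial_h\varphi.
\]
Applied to $\log h$ and to the coordinates of $v=(u-\xi)/h$, this gives
\begin{equation}\label{eq:hess}
\Hess(\log h)(X,X)=-\|U\|^2,\qquad dv(X)=U-\tau v,\qquad\Hess v_i(X,X)=v_i\|X\|^2.
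\end{equation}
So $q=\|v\|_A^2$ satisfies
\[
dq(X)=2\ip{v}{U-\tau v}_A,\qquad\Hess q(X,X)=2\|U-\tau v\|_A^2+2q\|X\|^2.
\]
Since $\omega=\log(1+q)$ and $\|U-\tau v\|_A\le\sqrt{1+q}\,\|X\|$, both upper bounds follow.

For the lower bound put $a=\|U\|_A^2$ and $c=\ip vU_A$. Then $a\le\|U\|^2$ and $c^2\le qa$. If $q=0$, the Hessian equals $2a$. Otherwise,
\begin{align*}
\tfrac12(1+q)^2\Hess\omega(X,X)&=\tfrac12(1+q)\Hess q(X,X)-\tfrac12dq(X)^2\\
&\ge(1+q)\bigl[(1+q)a-2c\tau+2q\tau^2\bigr]-2(c-q\tau)^2\\
&=(1+q)^2a-2c^2+2(q-1)c\tau+2q\tau^2\\
&\ge(1+q)^2\Bigl(a-\frac{c^2}{2q}\Bigr)\ge\tfrac12(1+q)^2a,
\end{align*}
where the last line begins by minimizing over $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
\emph{The manifold.} The sectional curvatures of $\N$ lie between $-\nu''/\nu=-\gamma$ and $(1-\nu'^2)/\nu^2$ \cite{Petersen}. Integrating $0\le(\nu'^2)'=\gamma(\nu^2)'\le(\nu^2)'$ gives $0\le\nu'^2-1\le\nu^2$. So $\N$ is a Hadamard manifold with curvature in $[-1,0]$.

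With $\varrho=d(o,\cdot)$, the Hessian of $\frac12\varrho^2$ has eigenvalues $1$ and $\varrho\nu'/\nu$, and the latter lies in $[1,1+\varrho]$ by \eqref{eq:comp}. For $\varrho\ge5R$, the function $\nu$ is affine, with nonpositive intercept because it is convex and $\nu(0)=0$. So $\varrho\nu'/\nu$ is nonincreasing there, and it is at most $1+5R$ everywhere. The ball $\Ball(o,4R)$ is convex, so distances within it are hyperbolic.

\emph{The core.} Condition $S$ on $\|\xi\|\le2$; by Lemma~\ref{lem:quad}, this changes probabilities by $o(1)$. Put $\Lambda=6R/\delta\ge54R$ and $\beta=\log h+R$. Then \eqref{eq:P} reads $P=\frac12\beta^2+\Lambda\omega$, with $\omega$ centered at $s\xi$. We have $P\ge0=P(x^*)$. Moving from $o$ horizontally and then vertically shows that $d(o,x^*)\le R+2<2R$.

On $\Ball(o,4R)$ we have $|\beta|\le5R$. By \eqref{eq:hess} and Lemma~\ref{lem:lift},
\[
\Hess P(X,X)=\tau^2-\beta\|U\|^2+\Lambda\Hess\omega(X,X)\ge\tau^2+R\|U\|^2\ge\|X\|^2.
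\]
On the same ball, $\Hess P\preceq5\Lambda I$ and $\|\nabla P\|\le3\Lambda$. Since $\omega\le2d(\cdot,x^*)\le12R$ there, also $P\le13\Lambda R$.

\emph{Gluing.} Define
\[
G=\tfrac12\varrho^2+24\Lambda\sqrt{R^2+\varrho^2}-60\Lambda R.
\]
On both manifolds, the Hessian eigenvalues of $\sqrt{R^2+\varrho^2}$ lie in $[0,2]$: the radial one is at most $1/R$, and the others are at most $(1+\varrho)/\sqrt{R^2+\varrho^2}$. Hence $G$ satisfies (b), and $\|\nabla G\|\le25\Lambda$ on $\Ball(o,4R)$. Moreover, $G\le-\Lambda R$ for $\varrho\le2R$, and $G\ge15\Lambda R$ for $\varrho\ge3R$.

Fix a smooth convex $\psi$ with $\psi(t)=0$ for $t\le-1$ and $\psi(t)=t$ for $t\ge1$. Set
\[
F=G+\Lambda R\,\psi\Bigl(\frac{P-G}{\Lambda R}\Bigr)\quad\text{on }\Ball(o,4R),\qquad F=G\quad\text{elsewhere}.
\]
Then $F=P$ for $\varrho\le2R$ and $F=G$ for $\varrho\ge3R$, so $F$ is smooth. On $\Ball(o,4R)$,
\[
\Hess F=\psi'\Hess P+(1-\psi')\Hess G+\frac{\psi''}{\Lambda R}\,d(P-G)\otimes d(P-G).
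\]
Here $0\le\psi'\le1$, and the last term is positive semidefinite with norm $O(\Lambda)$. This proves (b). Part (c) follows from the bounds above and $0\le\psi(t)\le\max\{t,0\}+1$. Part (a) holds because $F$ is convex and equals $P$ near $x^*$.

\emph{Hardness.} A query to $F$ can be answered with at most one query to $\phi$. If $\hat x\notin\Ball(o,4R)$, then $d(\hat x,x^*)\ge2R$. Otherwise write $\hat x=(\hat u,h)$. The distance from $x^*$ to the vertical geodesic through $\hat x$ is $\arsinh(e^R\|\hat u-s\xi\|)$. Lemma~\ref{lem:quad}, applied to the output $\hat u/s$, gives the first claim of (d). The second follows from $\arsinh(\frac14e^{3R/4})\ge\frac34R-\log2\ge R/2$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Factor $j$ has curvature in $[-\theta^{-2j},0]$, which gives the claim about $\M$. Below, norms and distances on a single factor are those of $\N$. Scaling a metric does not change its connection.

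\emph{Conditioning.} By Proposition~\ref{prop:block}, $-9C_1R^2\le H_j\le0$ and $\|\nabla H_j\|=O(R)$. Also $F_j\ge\frac12d^2(\cdot,x_j^*)$, where $x_j^*$ minimizes $F_j$. So the derivatives of $\chi$, evaluated at $F_j/R^2$, vanish outside $\Ball(x_j^*,R/2)$, and on that ball $\|\nabla F_j\|=O(R)$.

For a tangent vector $V=(V_0,\dots,V_J)$ put $a_j=\theta^j\|V_j\|$, so that $\|V\|^2=\sum a_j^2$. With the convention $\chi_{-1}=1$, the quantity $\Hess f(V,V)$ is the sum over $j$ of the following terms, the last three occurring only for $j\ge1$:
\begin{align*}
\theta^{2j}\bigl[(1-\chi_{j-1})\Hess G+\chi_{j-1}\Hess F_j\bigr](V_j,V_j)&\in[a_j^2,\ 9C_1Ra_j^2],\\
\theta^{2j}R^{-2}\chi'H_j\Hess F_{j-1}(V_{j-1},V_{j-1})&\in[0,\ O(R)a_{j-1}^2],\\
\theta^{2j}R^{-4}\chi''H_j\,dF_{j-1}(V_{j-1})^2&=O(\theta^2)\,a_{j-1}^2,\\
2\theta^{2j}R^{-2}\chi'\,dF_{j-1}(V_{j-1})\,dH_j(V_j)&=O(\theta)\,a_{j-1}a_j.
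\end{align*}
The second term is nonnegative because $\chi'\le0$ and $H_j\le0$. All implied constants are universal. For a small universal $\theta$ we obtain $\frac12I\preceq\Hess f\preceq O(R)I$.

Near $x^*=(x_0^*,\dots,x_J^*)$ all $\chi_j$ equal $1$, so $f$ differs from $\sum\theta^{2j}F_j$ by a constant. Thus $x^*$ is the minimizer. Its distance from the start is at most $(R+2)/\sqrt{1-\theta^2}\le2R$.

\emph{Hardness.} We use the usual coupling with a truncated oracle, as in \cite{CDHS}. Let $T=\lfloor R/8\rfloor$. Treat the output as one more query, and divide the queries into windows $0,\dots,J$ of at most $T$ consecutive queries each. Let $f^{(j)}$ be \eqref{eq:chain} with $\chi_i$ replaced by $0$ for all $i\ge j$; it involves only $F_0,\dots,F_j$. Consider the modified run in which queries in window $j$ are answered using $f^{(j)}$.

Fix $i$, and condition on all $F_l$ with $l\ne i$. In the modified run, each query point in windows $0,\dots,i$ is computed from at most $T$ queries to $F_i$. By Proposition~\ref{prop:block}(d), its $i$th component is at distance at least $R/2$ from $x_i^*$ with probability $1-o(1)$. By a union bound, this holds for all $i$ and all such points at once, with probability $1-o(1)$.

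On this event, a point $x$ in window $j$ has $F_i(x_i)\ge R^2/8$ for all $i\ge j$. So these $\chi_i$ and their differentials vanish at $x$, and $f^{(j)}$ has the same value and gradient at $x$ as $f$. By induction over the queries, the modified run coincides with the true run. Taking $i=J$ gives $d(\hat x,x^*)\ge\theta^JR/2$.
\end{proof}

\subsection{Proof of the lower bounds in Theorem~\ref{thm:main}}

In each case below we take $n$ so large that every algorithm fails with probability at least $9/10$ on the random instance. By averaging, each algorithm then fails with this probability on some fixed instance.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We may rescale the metric and the function. So it suffices to give instances with condition number at most $\kappa$, radius $r'$ and curvature bound $K'$, where $r'\sqrt{K'}\le r\sqrt K$, on which the error exceeds $\eps r'$. It also suffices to treat the two terms of $\mathcal T$ separately.

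\emph{The Euclidean term.} Use $\phi$ on $\R^n$, with $\delta=1/\kappa$, starting point $0$ and $r'=2$. By Lemma~\ref{lem:quad}, the algorithm fails if $T<\frac16\sqrt\kappa\log\frac1{8\eps}$. This threshold is $\Omega(\sqrt\kappa\log(1/\eps))$. If $\min\{\kappa,\zeta\}$ is bounded by a constant, it is also $\Omega(\mathcal B)$. We may therefore assume that $\kappa$ and $\zeta=r\sqrt K$ both exceed a large universal constant.

\emph{The burn-in for $\zeta\le\kappa$.} Use $F$ on $\N$, started at $o$, with
\[
R=\min\{\zeta/2,\ \kappa/(9C_1)\}\ge16,\qquad\delta=C_1R/\kappa,\qquad s=1,\qquad r'=2R,\qquad K'=1.
\]
By Proposition~\ref{prop:block}, the error is at least $r'/4$ whenever $T\le R/(24\sqrt\delta)=\sqrt{\kappa R/C_1}/24$. This threshold is $\Omega(\sqrt{\kappa\zeta})$.

\emph{The burn-in for $\zeta>\kappa$.} Use Proposition~\ref{prop:chain} with $R=\kappa/C_2\ge16$ and $r'=2R\le\kappa$. Let $J\ge0$ be the largest integer with $\theta^{-J}\le\min\{\zeta/\kappa,1/(8\eps)\}$. Then $r'\sqrt{K'}=r'\theta^{-J}\le\zeta$. With fewer than $(J+1)\lfloor R/8\rfloor=\Omega(\mathcal B)$ queries, the error is at least $\theta^Jr'/4\ge2\eps r'$.
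\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Scale so that $K=1$, and use $F$ on $\HH^{n+1}$ with $\delta=2C_1R/\kappa$ and one of the two values of $R$ below. In both cases $\Ball(x^*,10r)\subset\Ball(o,32+11r)$. If $\kappa\ge C\zeta$ with $C$ large, then $\delta\le1/9$, and $\Hess F\preceq(\kappa/2+32+11r)I\preceq\kappa I$ on that ball.

First, if $r\ge32$, take $R=r/2$, $s=1$ and $x_0=o$. As before, the error is at least $r/4$ unless $T=\Omega(\sqrt{\kappa\zeta})$.

Second, for any $r$, take $R=16$, $s=\frac12e^{-R}\min\{1,r\}$ and $x_0=(0,e^{-R})$. Then $d(x_0,x^*)\le e^Rs\|\xi\|\le r$. Since $\min\{1,r\}=r/\zeta$, Proposition~\ref{prop:block}(d) bounds the error from below by
\[
\arsinh\Bigl(\frac r{8\zeta}e^{-6T\sqrt\delta}\Bigr)\ge\frac r{9\zeta}e^{-6T\sqrt\delta}.
\]
So the algorithm fails if $T<\frac1{6\sqrt\delta}\log\frac1{9\eps\zeta}$, where $1/\sqrt\delta=\Theta(\sqrt\kappa)$.

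If $r<32$, the second threshold is $\Omega(\mathcal T)$, because $\eps\le2^{-10}$. If $r\ge32$, the larger of the two thresholds is $\Omega(\mathcal T)$, because $\log\frac1\eps=\log\frac1{9\eps\zeta}+O(\sqrt\zeta)$.
\end{proof}

\section{Details of Section~\ref{sec:special}}

\begin{proof}[Proof of Proposition~\ref{prop:cases}]
In (i) and (ii) the step has length $\lambda\|\nabla f(y)\|\le d(y,x^*)$, so it stays in the ball where $f$ is smooth.

(i) Here $g=\nabla f(y)$ and $\ell=\lambda\|g\|$. Smoothness gives
\[
f(y)\ge f(x)+\lambda\bigl(1-\tfrac{\lambda L}2\bigr)\|g\|^2\ge f(x)+\tfrac\lambda2\|g\|^2+\tfrac{1-\sigma^2}{2\lambda}\ell^2.
\]
Combine this with $f(u)\ge f(y)+\ip g{\Log_yu}$.

(ii) Here $g=\nabla f(x)$, $Y=\Log_xy=\lambda\Gamma_y^x\nabla f(y)$ and $\ell=\|Y\|=d(x,y)$. Smoothness gives $\|Y-\lambda g\|\le\sigma\ell$, that is, $\ip gY\ge\frac\lambda2\|g\|^2+\frac{1-\sigma^2}{2\lambda}\ell^2$. Combine this with $f(u)\ge f(x)+\ip g{\Log_xu}$.

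(iii) On $T_w\M$ define
\[
\underline f(V)=f(w)+\ip{v-\mu X}{V}+\tfrac\mu2\|V\|^2,\qquad\Theta(V)=\underline f(V)+\tfrac1{2\lambda}\|V-Y\|^2.
\]
Strong convexity gives $f(u)\ge\underline f(\Log_wu)$ for all $u$. The quadratic $\Theta$ is minimized at $Y-\lambda g$, where $\nabla\underline f=g$, and
\[
\Theta(X)-\min\Theta=\frac{\|X-Y+\lambda v\|^2}{2\lambda(1+\lambda\mu)}.
\]
Multiplying the hypothesis by $(1+\lambda\mu)/\lambda$ therefore gives $\Theta(X)-\min\Theta+f(x)-\underline f(X)\le\frac{\sigma^2}{2\lambda}\ell^2$. Equivalently, $\min\Theta\ge f(x)+\frac{1-\sigma^2}{2\lambda}\ell^2$. The tangent plane of $\underline f$ at $Y-\lambda g$ gives
\[
\underline f(V)\ge\min\Theta+\tfrac\lambda2\|g\|^2+\ip g{V-Y},
\]
and \eqref{eq:step} follows.

The last claim is trivial if $w=y$. If $d(x,w)\le\frac13d(x,y)$, the triangle inequality gives $d(x,w)\le\frac12d(w,y)$. Hence $\ell\ge d(w,y)-d(w,x)\ge\frac12d(w,y)$.
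\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
Proposition~\ref{prop:warm} gives the upper bound $O(1/\eps)$. If $\zeta\le1/\eps$, run the warm-up and then Algorithm~\ref{alg}, with $M$ and $N$ chosen as in the second case of a stage with $Z=\zeta$. As in the proof of Corollary~\ref{cor:stage}, the gap after $k$ iterations is $O(\zeta Lr^2/k^2)$. The total cost is $O(\zeta+\sqrt{\zeta/\eps})=O(\sqrt{\zeta/\eps})$.

For the lower bound, apply Theorem~\ref{thm:main}(2) with $\kappa=2^{-21}/\eps\ge9$ and relative distance $2^{-10}$. A failure there leaves a gap larger than $\frac\mu22^{-20}r^2=\eps Lr^2$, and $\mathcal T=\Omega(\min\{\kappa,\sqrt{\kappa\zeta}\})$.

For hyperbolic space, scale so that $K=1$. Take $R=r/2$, $s=1$ and $\delta=64C_1R\eps\le1/9$, and omit the term $\frac12\varrho^2$ from $G$ in the proof of Proposition~\ref{prop:block}. The gluing inequalities and part (d) are unchanged. Now $F$ is g-convex and globally $L$-smooth with $L=C_1R/\delta$. It equals $P$, and so is $1$-strongly g-convex, on $\Ball(x^*,R/2)\subset\Ball(o,2R)$. By convexity, $F\ge R^2/8=2\eps Lr^2$ at all points at distance at least $R/2$ from $x^*$. By part (d), more than $R/(24\sqrt\delta)=\Omega(\sqrt{\zeta/\eps})$ queries are needed.
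\end{proof}

\end{document}
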